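# Jacquet modules, Lubin–Tate spaces and the cuspidal cohomology of unitary and orthogonal Rapoport–Zink towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, degree by degree, the cuspidal part of the $\ell$-adic cohomology of the basic local Shimura varieties of type $U(1,n-1)$ and $SO(n-2,2)$, for every $n$ and every $p$-adic field. A cuspidal representation whose parameter has largest Jordan block of size $a$ occurs in exactly $a$ consecutive degrees. The proof computes the Jacquet modules of the cohomology by means of Boyer's theorem on Lubin–Tate spaces.

## 1. Introduction

Boyer computed every cohomology group of the Lubin–Tate tower in [Bo1], and explained the shape of the answer through the mirabolic group in [Bo2]. One of the two groups acting on that tower is compact modulo its centre. His theorem therefore answers the following question: given a cuspidal representation of one group, with what is it paired in each degree?

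The next towers to consider are the unitary and orthogonal ones. For these groups the parameter of a cuspidal representation is often nontrivial on $SL_2$, and the following was known.

- For parameters trivial on $SL_2$, the answer is predicted by the Kottwitz conjecture. See [BMN], [BMHN] and [Pen] for results over unramified fields.
- For all discrete parameters, [HKW] gives the alternating sum of the cohomology groups, modulo induced representations and without the Weil group action.
- Ito and Mieda found that cuspidal representations occur outside the middle degree. They announced descriptions for $GU(1,2)$ and $GSp_4$, cf. [Ito], [Mie].

We answer the question in every rank. Let $G$ and $J$ be the two groups acting on the tower, $d$ its dimension, $H^\bullet_c$ its cohomology and $W$ the Weil group. The parameter of an irreducible cuspidal representation $\pi$ of $G$ has the form
$$\varphi=\bigoplus_\sigma \varphi_\sigma\boxtimes\bigl(S_{a_\sigma}\oplus S_{a_\sigma-2}\oplus\cdots\bigr).\tag{1.1}$$
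Here $\sigma$ runs over finitely many cuspidal representations of general linear groups, $\varphi_\sigma$ is the parameter of $\sigma$, and $S_b$ is the $b$-dimensional irreducible representation of $SL_2$. Below, $r_m$ is a Jacquet functor and $LT_x$ is the representation occurring in Boyer's theorem, cf. §§3–4.

**1.2. Theorem.** *For every $i\in\mathbb Z$ there is an isomorphism of $J\times W$-representations*
$$\operatorname{Hom}_G(\pi^\vee,H_c^{d+i})\simeq\bigoplus_{\sigma\,:\ 0\le i<a_\sigma}\Pi_{\sigma,i}\boxtimes\varphi_\sigma\Bigl(\frac{a_\sigma-1-d}{2}-i\Bigr),$$
*where the $\Pi_{\sigma,i}$ are irreducible. Fix $\sigma$, a representation of $GL_g$, and write $a_\sigma=2h+1$ and $x=h-i$.*

1. *The representation $\Pi_{\sigma,0}$ is square integrable with parameter $\varphi$. It is cuspidal if and only if $h=0$.*
2. *If $h>0$, there is a cuspidal representation $\pi_\sigma$, independent of $i$, such that*
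$$r_{2hg}(\Pi_{\sigma,i})\simeq\bigl(LT_x[1-h,h]\oplus LT_x[-h,h-1]\bigr)\boxtimes\pi_\sigma .$$
3. *For $0<i\le h$, $\Pi_{\sigma,i}$ is the Langlands subrepresentation of $\mathrm{St}[-h,x]\rtimes\theta_x$. Here $\theta_x$ is the unique irreducible subrepresentation of $\sigma\nu^{x+1}\times\cdots\times\sigma\nu^{h-1}\rtimes\pi_\sigma$. For all $i$, $\Pi_{\sigma,2h-i}$ is the Aubert dual of $\Pi_{\sigma,i}$.*
4. *Suppose that $G$ is unitary or odd orthogonal. Then the sign character of $\Pi_{\sigma,0}$ is that of $\pi$, changed at the single block $\varphi_\sigma\boxtimes S_{a_\sigma}$.*

Thus $\pi^\vee$ occurs exactly in the degrees $d,\dots,d+\max_\sigma a_\sigma-1$. A pair of cuspidal representations of $G$ and $J$ can occur only in degree $d$. The Weil group sees only the largest block attached to each $\sigma$. The smaller blocks, which appear in the formula of [HKW], arise when the nontempered $\Pi_{\sigma,i}$ are expanded in standard modules.

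The proof rests on two stratifications.

- The first expresses the Jacquet modules of the cohomology through Lubin–Tate spaces. By Boyer's theorem, their first exponent then equals the Galois exponent, which leaves very few possible representations.
- The second places the cohomology inside a Jacquet module of a larger classical group. This excludes unwanted cuspidal constituents, which the first cannot detect.

We use the endoscopic classification and its compatibility with the construction of Fargues–Scholze, as stated in 3.1 and §8. Our theorem has the same status as that classification, which is conditional on the twisted weighted fundamental lemma, cf. [DHKZ, §1]. For even orthogonal groups we do not identify the sign character of $\Pi_{\sigma,0}$.

## 2. Geometry of the unitary and orthogonal towers

**2.1. Notation.** Let $F/\mathbb Q_p$ be finite. Let $E=F$ in the orthogonal case, and let $E/F$ be quadratic in the unitary case. Write $c$ for the generator of $\operatorname{Gal}(E/F)$ and $W=W_E$.

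Fix $\ell\ne p$ and $\Lambda=\overline{\mathbb Q}_\ell\simeq\mathbb C$. Put $\nu=|\det|_E$. Uniformizers correspond to geometric Frobenius elements, so $\nu$ corresponds to $\Lambda(1)$. We write $\tau(x)=\tau\otimes\nu^x$.

Let $V$ be a nondegenerate hermitian space of dimension $n\geq1$, or a nondegenerate quadratic space of dimension $n\ge3$. Let $V'$ be the other space of that dimension, with the same discriminant in the quadratic case. We write $G(V)$ for $U(V)$, for $SO(V)$ when $n$ is odd, or for $O(V)$ when $n$ is even. Put $G=G(V)$ and $J=G(V')$, with identity components $G^\circ$ and $J^\circ$. Put $d=n-1$ in the unitary case and $d=n-2$ in the orthogonal case.

Let $\mathcal B_n$ be the stack of $G$-bundles on the Fargues–Fontaine curve. We view them as vector bundles with a form on the curve attached to $E$. The semistable locus is the open substack
$$j:[*/G]\sqcup[*/J]\hookrightarrow\mathcal B_n,$$
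whose points are $V\otimes\mathcal O$ and $V'\otimes\mathcal O$.

**2.2. Definition.** Let $z\in\mathrm{Div}^1_E$ have local equation $t$, and put $\bar z=c(z)$. Let $L\subset\mathcal E|_z$ be a line, isotropic in the orthogonal case. The *modification of $\mathcal E$ along $L$* is defined as follows.

- In the unitary case, enlarge $\mathcal E$ by $t^{-1}L$ at $z$ and take the dual lattice at $\bar z$.
- In the orthogonal case, choose a local hyperbolic pair $(\xi,\xi')$ with $\xi$ lifting $L$, and replace it by $(t^{-1}\xi,t\xi')$.

The inverse is a modification of the same kind at $\bar z$. Let $h_1,h_2$ be the source and target maps of this correspondence, with $h_2$ also remembering $z$. The operator
$$T=h_{2!}h_1^*[d](d/2)$$
is the Hecke operator of the standard representation. It carries an action of $W$, and preserves compact objects and ULA objects [FS, IX.2].

The tower $M_\infty$ classifies the modifications $V\otimes\mathcal O\dashrightarrow V'\otimes\mathcal O$ at a fixed geometric point $z$. It is the basic local Shimura variety at infinite level, or two copies of it when $G=O(V)$. We put $H^i_c=\varinjlim_K H^i_c(M_\infty/K,\Lambda)$.

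**2.3. Notation.** For a representation $\pi$ of $G$, let $A(\pi)$ be the restriction of $Tj_!\pi$ to $[*/J]$. By [FS, IX.3],
$$A(\pi)=R\Gamma_c(M_\infty)\otimes^{\mathbb L}_G\pi\,[d](d/2).$$
The centre of $G$ is compact. Hence, for $\pi$ irreducible and cuspidal, $A(\pi)$ has finite length and
$$H^iA(\pi)=\operatorname{Hom}_G(\pi^\vee,H_c^{d+i})(d/2).$$

*Remark.* The six operations in §5 are applied with torsion coefficients, as in [GHW]. The representations to which we apply them have stable lattices, and we work modulo $\ell^k$. Hecke operators, constant terms and Eisenstein functors on a fixed component preserve ULA objects [HHS, Theorem 1.2.1]. The invariants of the stalks under open pro-$p$ subgroups are therefore perfect complexes. Our isomorphisms, exact sequences and spectral sequences thus pass to the limit over $k$, and we state them with coefficients in $\Lambda$.

## 3. Cuspidal representations of classical groups

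We write $\times$ and $\rtimes$ for normalized induction. The functor $r_m$ is the normalized Jacquet functor for the stabilizer of an isotropic subspace of dimension $m$.

Let $\sigma$ be a unitary cuspidal representation of $GL_g(E)$. We call it *self-dual* if $\sigma^c\simeq\sigma^\vee$. Once $\sigma$ is fixed, $[u,v]$ denotes the segment $\{\sigma\nu^u,\dots,\sigma\nu^v\}$, and $\mathrm{St}[u,v]$ is its essentially square integrable representation.

**3.1. Known results.** The parameter of a square integrable representation is a multiplicity-free sum of blocks $\varphi_\sigma\boxtimes S_b$ with $\sigma$ self-dual. The parity of $b$ is determined by $\sigma$, $E/F$ and the parity of $n$. We use three facts.

**(a)** The parameter of a cuspidal $\pi$ has the form (1.1). If a self-dual $\sigma$ does not occur in it, put $a_\sigma=0$ or $-1$ according to the allowed parity. For real $y$, the representation $\sigma\nu^y\rtimes\pi$ is reducible exactly when $y=\pm\alpha$, where $\alpha=(a_\sigma+1)/2$. See [Mœ], [MR].

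**(b)** If $\rho$ is cuspidal with $\alpha=h-1$, then $\mathrm{St}[1-h,h]\rtimes\rho$ has exactly two irreducible subrepresentations, and they are not isomorphic [MT].

**(c)** In the standard representation, the Fargues–Scholze parameter of an irreducible representation is the semisimplification $\varphi^{ss}$ of its parameter [DHKZ, Theorem II]. This extends [BMHN] and [Pen].

In particular, for $\pi$ cuspidal and $a_\sigma=2h+1$, we have
$$[\varphi^{ss}:\varphi_\sigma(x)]=\max(h+1-|x|,0)\qquad(x\in h+\mathbb Z).\tag{3.2}$$

**3.3. Definition.** Let $\rho$ be cuspidal. We call $(y_1,\dots,y_k;\rho)$ a *word* of an admissible representation $\Theta$ if $\sigma\nu^{y_1}\boxtimes\dots\boxtimes\sigma\nu^{y_k}\boxtimes\rho$ occurs in the corresponding Jacquet module. Words are counted with multiplicity. The same terminology applies to general linear groups.

By the geometric lemma, the words of $\mathrm{St}[u,v]\rtimes\rho$ are the shuffles of
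$$(v,v-1,\dots,k+1)\quad\text{and}\quad(-u,-u-1,\dots,-k),\qquad u-1\le k\le v.\tag{3.4}$$

**3.5. Lemma.** *Let $\rho$ be cuspidal, with reducibility point $\alpha$ for a self-dual $\sigma$. Let $\Theta$ be admissible.*

1. *If $y\ne\pm\alpha$, the words $(w,y;\rho)$ and $(w,-y;\rho)$ have the same multiplicity in $\Theta$. If moreover $y=0$, this multiplicity is even.*
2. *If $\alpha=\frac12$ and $(\frac12,\frac12;\rho)$ is a word of $\Theta$, then so is $(\frac12,-\frac12;\rho)$.*
3. *Let $h\ge\frac12$ and $\alpha=|h-1|$. Suppose that $\Theta$ is irreducible and that its only word of maximal length is $(h,h-1,\dots,1-h;\rho)$. Then $\Theta$ is square integrable, it embeds in $\mathrm{St}[1-h,h]\rtimes\rho$, and this word has multiplicity one.*

*Proof.* (1) The only irreducible representation with cuspidal support $(\sigma\nu^y,\rho)$ is $\sigma\nu^y\rtimes\rho$. Its words are $(y;\rho)$ and $(-y;\rho)$. Now take Jacquet modules in stages.

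(2) The word $(\frac12,\frac12;\rho)$ occurs twice in $\sigma\nu^{1/2}\times\sigma\nu^{1/2}\rtimes\rho$. By (3.4), both occurrences come from constituents of $\mathrm{St}[-\frac12,\frac12]\rtimes\rho$. This representation is unitary, so each constituent is a subrepresentation. Frobenius reciprocity gives the second word.

(3) Casselman's criterion gives square integrability, and Frobenius reciprocity gives the embedding. By (3.4), the word occurs in $\mathrm{St}[1-h,h]\rtimes\rho$ once if $h=\frac12$, and twice otherwise. In the second case it occurs in both subrepresentations of 3.1(b). ∎

Let $\Pi$ be irreducible, and suppose that the Levi subgroup of its cuspidal support has $r$ general linear factors. Then $\operatorname{Ext}^k_J(\Pi,C_c^\infty(J))$ vanishes for $k\ne r$ [SS]. The contragredient of $\operatorname{Ext}^r$ is the Aubert dual $\widehat\Pi$. For the full orthogonal group we take this as the definition.

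## 4. The Lubin–Tate representations

**4.1. Notation.** Let $x\in\Delta=[u,v]$. We write $LT_x\Delta$ for the irreducible subrepresentation of $\mathrm{St}[u,x]\times\mathrm{Speh}[x+1,v]$. Its words are the orderings of $\Delta$ which begin with $x$ and whose initial parts are all intervals. Each occurs once [Zel, §2]. We put $LT_x\Delta=0$ if $x\notin\Delta$.

On the stack $\mathrm{Bun}_m$ of vector bundles of rank $m$, consider the inclusions $\mathcal F_1\subset\mathcal F_2$ of colength one at $z$. Let $T^+$ be the resulting Hecke operator from $\mathcal F_1$ to $\mathcal F_2$, normalized by $[m-1](\frac{m-1}2)$.

Put $D^\times=\operatorname{Aut}\mathcal O(-1/m)$. For a complex $B$ of smooth $D^\times$-representations, let $\mathcal L(B)$ be the stalk of $T^+j_!B$ at $\mathcal O^m$. Every irreducible representation of $D^\times$ is the Jacquet–Langlands transfer $\delta_\Delta$ of some $\mathrm{St}\,\Delta$.

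**4.2. Theorem** (Boyer, [Bo1, Théorème 2.3.5], [Bo2, §7]). *For $\Delta=[u,v]$ and $k\in\mathbb Z$,*
$$H^k\mathcal L(\delta_\Delta)\simeq LT_{v-k}\Delta\boxtimes\varphi_\sigma(v-k).$$

The conventions can be checked on the trivial representation for $m=2$. The formula then says that Drinfeld's half-plane has $H^1_c=\mathrm{St}$ and $H^2_c=\Lambda(-1)$.

*Remark.* The cohomology of the Lubin–Tate tower is compactly induced from $\mathcal O_D^\times$, hence projective over $D^\times$. So the functors $\mathcal L^i=H^i\mathcal L$ are exact on representations. For a complex $B$, the group $H^k\mathcal L(B)$ has a filtration with graded pieces $\mathcal L^i(H^{k-i}B)$.

## 5. Two stratifications

Let $\mathcal P_m$ classify pairs $(\mathcal E,\mathcal F)$, where $\mathcal F\subset\mathcal E$ is an isotropic subbundle of rank $m$. Consider the maps
$$\mathcal B_n\xleftarrow{\ \mathfrak p\ }\mathcal P_m\xrightarrow{\ \mathfrak q\ }\mathrm{Bun}_m\times\mathcal B_{n-2m},\qquad \mathfrak q(\mathcal E,\mathcal F)=(\mathcal F,\mathcal F^\perp/\mathcal F).$$
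Put $CT_m=\mathfrak q_!\mathfrak p^*$, and let $CT^k_m$ be its restriction to the locus $\deg\mathcal F=k$.

The modulus character of the parabolic subgroup is $\nu^e$, where $e=d-m+1$. A subbundle of a trivial bundle has degree at most $0$, with equality only if it is constant. Extensions of trivial bundles are trivial. So for every representation $\rho$ of $G$,
$$CT_m^k(j_!\rho)=0\quad(k>0),\qquad CT_m^0(j_!\rho)=j_!\bigl(\nu^{-e/2}\otimes r_m\rho\bigr).\tag{5.1}$$
For the normalization, see [HHS, §1.2].

The next statement is the minuscule case of a filtration familiar from geometric Eisenstein series [BG]. Its general form on the Fargues–Fontaine curve is announced in [HHS].

**5.2. Proposition.** *The complex $CT_m(TK)$ has a $W$-equivariant filtration with graded pieces*
$$T^+CT_m(K)[e](e/2),\qquad T'\,CT_m(K),\qquad T^-CT_m(K)[-e](-e/2).$$
*Here $T'$ is the Hecke operator of $\mathcal B_{n-2m}$, and $T^-$ lowers $\mathcal F$ by one at $\bar z$.*

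*Proof.* By base change, $CT_m(TK)$ is computed on the stack of modifications $\mathcal E_1\dashrightarrow\mathcal E_2$ equipped with an isotropic subbundle $\mathcal F_2\subset\mathcal E_2$. Stratify it by the position, relative to $\mathcal F_2\subset\mathcal F_2^\perp$, of the line defining the inverse modification.

On each stratum there are local bases in which $\mathcal F_2$ is standard and the modification is diagonal. Hence $\mathcal F_2$ induces a subbundle $\mathcal F_1\subset\mathcal E_1$, compatibly with base change. The strata are thereby identified with the stacks of $(\mathcal E_1,\mathcal F_1,z,L)$ satisfying one of the following conditions.

- $L\subset\mathcal F_1|_z$. Then $\mathcal F_1$ is enlarged along $L$, and $\mathcal F_1^\perp/\mathcal F_1$ is unchanged.
- $L\subset\mathcal F_1^\perp|_z$ and $L\not\subset\mathcal F_1|_z$. Then only $\mathcal F_1^\perp/\mathcal F_1$ is modified, along the image of $L$.
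- $L\not\subset\mathcal F_1^\perp|_z$. Then $\mathcal F_1$ is lowered at $\bar z$, and $\mathcal F_1^\perp/\mathcal F_1$ is unchanged.

The lines inducing a given modification of $(\mathcal F_1,\mathcal F_1^\perp/\mathcal F_1)$ form affine spaces of dimensions $0$, $m$ and $e$ respectively. Excision and the projection formula give the result. ∎

From now on $\pi$ is irreducible and cuspidal, and $A=A(\pi)$. The first assertion below is a form of Boyer's trick.

**5.3. Corollary.** *We have $Tj_!\pi=j_!A$. For each $m$ there is a complex $B$ of representations of the product of $D^\times$ with the smaller classical group, such that*
$$r_mA\simeq\nu^{e/2}\otimes\mathcal L(B)(e/2).$$
*The group $W$ acts on the right side only through $\mathcal L$ and the Tate twist.*

*Proof.* By (5.1), $CT^k_m(j_!\pi)=0$ for $k\ge0$. Proposition 5.2 then gives $CT^k_m(Tj_!\pi)=0$ for $k>0$, and
$$CT_m^0(Tj_!\pi)=T^+CT_m^{-1}(j_!\pi)[e](e/2).$$

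Let $\mathcal E$ be non-semistable, and let $\mathcal F$ be its part of positive slopes. The fibre of $\mathfrak q$ through $(\mathcal E,\mathcal F)$ is the classifying stack of an extension of positive Banach–Colmez spaces. So the stalk of $CT_m(K)$ there is a shift of the stalk of $K$ at $\mathcal E$ [FS, V.2]. This proves the first assertion.

The complex $CT_m^{-1}(j_!\pi)$ is supported on the bundles $\mathcal F=\mathcal O^k\oplus\mathcal O(\frac{-1}{m-k})$. Suppose $k>0$. By the same argument, its stalk is a shift of that of the constant term for flags $\mathcal O^k\subset\mathcal F\subset\mathcal E$. By transitivity, this constant term factors through $CT_k^0(j_!\pi)=0$.

Only $\mathcal O(-1/m)$ remains. We take for $B$ the restriction of $CT_m^{-1}(j_!\pi)[e]$ to the locus where $\mathcal F\simeq\mathcal O(-1/m)$ and $\mathcal F^\perp/\mathcal F$ is semistable. ∎

The second stratification uses the simplest Zastava space. Let $\sigma$ be self-dual on $GL_g(E)$, and let $\widetilde V$ be the sum of $V'$ and $g$ hyperbolic planes.

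**5.4. Proposition.** *Put $K=\sigma\boxtimes(A\otimes\varphi_\sigma^\vee)$. There is a $GL_g(E)\times J\times W$-equivariant triangle*
$$K[-1]\longrightarrow Q\longrightarrow K(-1)[-2]$$
*with the following property. For every $y\in\frac12\mathbb Z$, there are an admissible complex $C_y$ of $G(\widetilde V)$-representations and a spectral sequence*
$$\nu^y\otimes H^i\bigl(W,H^k(Q)(1-y)\bigr)\Longrightarrow r_gH^{i+k}(C_y).$$

*Proof.* Put $s=\frac{d+g+1}2-y$, and let $\delta$ be the transfer of $\sigma\nu^s$ to $D^\times$. Consider the pairs $(\mathcal E,\mathcal F)$ with
$$\mathcal E\simeq\widetilde V\otimes\mathcal O,\qquad\mathcal F\simeq\mathcal O(-1/g),\qquad\mathcal F^\perp/\mathcal F\simeq V\otimes\mathcal O.$$
Let $C_y$ be the direct image with compact supports of $\delta\boxtimes\pi[d+g-1]$ from this stack to $[*/G(\widetilde V)]$. It is a stalk of an Eisenstein series, hence admissible.

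To compute $r_gC_y$, we add a constant isotropic subbundle $\mathcal X\subset\mathcal E$ of rank $g$. We then push forward to the stack of pairs $(\mathcal X,\mathcal E')$, where $\mathcal E'=\mathcal X^\perp/\mathcal X$, and twist by $\nu^{(d+g+1)/2}$. We stratify by the generic rank of
$$\beta:\mathcal F\longrightarrow\mathcal X^*:=\mathcal E/\mathcal X^\perp.$$

*(i) The strata where $\beta$ is not injective.* Since $\mathcal F$ is stable, the image of $\beta$ has degree at least $0$. It is therefore a constant subbundle. Its annihilator $\mathcal X_0=\mathcal X\cap\mathcal F^\perp$ is constant and nonzero. As $\operatorname{Hom}(\mathcal O,\mathcal F)=0$, it defines a nonzero isotropic subspace of $V$. Let $U_0$ be the unipotent radical of its stabilizer in $G$.

Fix $\mathcal X_0\subset\mathcal X$, the bundle $\overline{\mathcal E}=\mathcal X_0^\perp/\mathcal X_0$, and its subbundle $\mathcal F\oplus\mathcal X/\mathcal X_0$. The remaining data form a torsor on the curve under the group $U'$ of isometries of $\mathcal E$ which are trivial on $\mathcal F$, on $\mathcal X$ and on $\overline{\mathcal E}$. Inside $\overline{\mathcal E}$, the map
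$$\mathcal F^\perp\cap(\mathcal X/\mathcal X_0)^\perp\longrightarrow\mathcal F^\perp/\mathcal F$$
is surjective with kernel $\ker\beta$. So $U'$ is a central extension of $U_0$ by a sum of copies of $\ker\beta$, a bundle of negative slopes.

The fibre is therefore a torsor over $[*/U_0(F)]$ under a negative Banach–Colmez space. Its cohomology is a shift of $\delta\otimes\pi_{U_0(F)}$, which is zero.

*(ii) The open stratum.* Here $\det\beta$ defines a divisor $z$ of degree one. Away from $z$ and $\bar z$, the bundle $\mathcal F$ splits the filtration $\mathcal X\subset\mathcal X^\perp\subset\mathcal E$. By Beauville–Laszlo gluing, it suffices to describe $(\mathcal E,\mathcal F)$ near these points.

Choose a local splitting $\mathcal E=\mathcal X\oplus\mathcal E'\oplus\mathcal X^*$. Generically, $\mathcal F$ is a graph $v\mapsto(\zeta v,\eta v,v)$ with
$$\zeta+\zeta^*+\eta^*\eta=0.$$
A change of splitting replaces $(\eta,\zeta)$ by $(\eta+\eta_0,\ \zeta+\zeta_0-\eta_0^*\eta)$, where $(\eta_0,\zeta_0)$ is an integral solution of the same equation. The condition on $\beta$ says that the only pole of $(\eta,\zeta)$ is a simple pole at $z$, with residue of rank one.

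In the unitary case we can arrange that $\eta=\zeta=0$ at $\bar z$. The equation then gives $\zeta=0$ at $z$.

In the orthogonal case, the double pole in the equation shows that the residue of $\eta$ has isotropic image. We can therefore arrange that $\eta^*\eta=0$. Then $\zeta$ is skew-symmetric with residue of rank at most one. So it is integral, and can be made zero.

In both cases $(\mathcal E,\mathcal F)$ is classified by the polar part $t^{-1}\xi\otimes\lambda$ of $\eta$. This is an arbitrary tensor of rank one, with $\xi\in\mathcal E'|_z$ isotropic in the orthogonal case. The graph description shows two things:

- $\mathcal F\subset\mathcal X^*$ is the kernel of the linear form $\lambda$ at $z$;
- $\mathcal F^\perp/\mathcal F$ is the modification of $\mathcal E'$ along $\xi$.

The open stratum is thus a $\mathbb G_m$-torsor over the fibre product, over $\mathrm{Div}^1$, of two Hecke correspondences. They are $\mathcal F\subset\mathcal X^*$ at $z$ and $V\otimes\mathcal O\dashrightarrow\mathcal E'$ at $\bar z$.

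Parametrize $\mathrm{Div}^1$ by $\bar z$, which replaces $\varphi_\sigma$ by $\varphi_\sigma^c\simeq\varphi_\sigma^\vee$. By Theorem 4.2 and the Künneth formula, the fibre product has relative cohomology
$$\sigma\nu^{-s}\boxtimes\Bigl(A\otimes\varphi_\sigma^\vee\bigl(s-\tfrac{d+g-1}2\bigr)\Bigr).$$
After the twist by $\nu^{(d+g+1)/2}$ this is $\nu^y\otimes K(1-y)$. The cohomology of $\mathbb G_m$ now gives the triangle.

On the first correspondence, the character $\nu$ of $\operatorname{Aut}\mathcal F$ and the character $\nu(1)$ of $\operatorname{Aut}\mathcal X^*$ define the same local system. Indeed, taking determinants reduces this to the case $m=1$ of Theorem 4.2. By the projection formula, $Q$ is therefore independent of $y$.

Finally, $\mathrm{Div}^1$ is proper, and the cohomology of a local system on it is the cohomology of $W$. The Leray spectral sequence concludes the proof. ∎

## 6. Jacquet modules of the cohomology

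Let $\tau$ be an irreducible representation of $W$. Choose $\gamma\in\Lambda[W]$ acting on $\tau$ as an idempotent of rank one, and as zero on the other $W$-constituents of $\varphi^{ss}$ and $H^\bullet A$. Let $A_\tau$ be the direct summand of $A$ on which $\gamma-1$ is nilpotent. In the Grothendieck group,
$$[H^kA]=\sum_\tau[H^kA_\tau]\boxtimes\tau.$$
Excursion operators commute with $T$. So by 3.1(c), every $J$-constituent of $A$ has semisimplified parameter $\varphi^{ss}$.

The next lemma adapts the use of line bundles in the spectral action found in [AL] and [BMHN].

**6.1. Lemma.** *If $\tau$ does not occur in $\varphi^{ss}$, then $A_\tau=0$. If it occurs once, then $R\operatorname{Hom}_J(A_\tau,A_\tau)=\Lambda$.*

*Proof.* Under the spectral action for $G^\circ$ [FS, X.1], the operator $T$ comes from a vector bundle $\mathcal V$, with an action of $W$, on the stack of parameters. Restrict to the components containing the parameters of the constituents of $\pi|_{G^\circ}$. Let $R$ be the ring of global functions, $I$ the ideal of these one or two parameters, and $\widehat R$ the $I$-adic completion.

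Consider the compact sheaves supported on these components and killed by a power of $I$. The action of morphisms of vector bundles on them extends to $\widehat R$. Hence direct summands of vector bundles, defined over $\widehat R$, act on this category, compatibly with tensor products.

Let $\mu=[\varphi^{ss}:\tau]$. Modulo $I$, the characteristic polynomial of $\gamma$ on $\mathcal V$ is $(X-1)^\mu$ times a power of $X$. Hensel's lemma gives a summand $\mathcal V_\tau$ of rank $\mu$ over $\widehat R$. By Corollary 5.3, it sends $j_!\pi$ to $j_!A_\tau$.

If $\mu=0$, this functor is zero. If $\mu=1$, it is an equivalence, with inverse given by $\mathcal V_\tau^\vee$. This settles the case where $\pi|_{G^\circ}$ is irreducible. Otherwise $\pi$ is induced from a representation $\pi_0$ of $G^\circ$, and $A_\tau$ is induced from the corresponding complex $A_\tau(\pi_0)$. Then
$$R\operatorname{Hom}_J(A_\tau,A_\tau)=R\operatorname{Hom}_{J^\circ}(A_\tau(\pi_0),A_\tau)=R\operatorname{Hom}_{G^\circ}(\pi_0,\pi)=\Lambda.\qquad∎$$

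**6.2. Notation.** Fix $\sigma$ occurring in (1.1), and write $a_\sigma=2h+1$. For $x\in h+\mathbb Z$ put $A_x=A_{\varphi_\sigma(x)}$. By (3.2), $A_x=0$ for $|x|>h$, and the second assertion of Lemma 6.1 applies to $A_h$. Put
$$\Delta^+=[1-h,h],\qquad\Delta^-=[-h,h-1].$$

The following duality is due to Hamann [Ham], after Fargues and Mieda.

**6.3. Lemma.** *Let $\Pi$ be irreducible, with $r$ as in §3. Then $[H^kA_x:\Pi]=[H^{r-k}A_{-x}:\widehat\Pi]$.*

*Proof.* The adjoint $T^\vee$ of $T$ is given by the reversed correspondence. The unit and counit are equivariant for the diagonal action of $W$. Corollary 5.3 therefore gives $J\times W$-equivariant isomorphisms
$$R\operatorname{Hom}_J(A,C_c^\infty(J))=R\operatorname{Hom}(j_!\pi,T^\vee j_!C_c^\infty(J))=\operatorname{Hom}_G(\pi,R\Gamma_c(M_\infty))[d](d/2)=A(\pi^\vee).$$

In the orthogonal case all irreducible representations are self-dual. In the unitary case the contragredient is given by conjugation by an antilinear isometry [MVW, Ch. 4], and such isometries exchange $z$ and $\bar z$. In both cases, $\Pi\boxtimes\tau$ has the same multiplicity in $H^kA(\pi)$ as $\Pi^\vee\boxtimes\tau^c$ has in $H^kA(\pi^\vee)$. Since $\varphi_\sigma(x)^\vee=\varphi_\sigma(-x)^c$, the lemma follows. ∎

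Now apply Theorem 4.2 to Corollary 5.3. The functor $\mathcal L^0$ is exact and faithful, so the $H^kB$ have finite length. The twists by $\nu^{e/2}$ and $(e/2)$ translate the segment and the Galois exponent by the same amount. We obtain
$$[r_mH^kA_x]=\sum_{\substack{\Delta=[u,v]\ni x\\ (v-u+1)g=m}}LT_x\Delta\boxtimes B_\Delta^{\,k-(v-x)}.\tag{6.4}$$
The $B^k_\Delta$ are effective classes of representations of the smaller classical group, and **they do not depend on $x$**.

**6.5. Proposition.** *Suppose that a cuspidal representation $\rho$ occurs in some $B^k_\Delta$ in (6.4). Then $h>0$, $\Delta\in\{\Delta^+,\Delta^-\}$, and the reducibility point of $\rho$ is $|h-1|$.*

*Proof.* Some constituent of $A$ has cuspidal support $(\Delta,\rho)$. Write $a_\sigma(\rho)=2h'+1$. Comparing parameters with (3.2), we get, for all $y\in h+\mathbb Z$,
$$\mathbf 1_\Delta(y)+\mathbf 1_\Delta(-y)=\max(h+1-|y|,0)-\max(h'+1-|y|,0).$$
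As $\Delta$ is nonempty, $h'<h$. Taking $y=0$ or $y=\frac12$ gives $h-h'\le2$.

If $h-h'=2$, the equation forces $\Delta=\Delta^\pm$, and the reducibility point is $h'+1=h-1$.

Suppose $h-h'=1$. The left side is even at $y=0$, so $h$ is not an integer. Then $\Delta$ is $[\frac12,h]$ or $[-h,-\frac12]$, and the reducibility point is $h$. For $h=\frac12$ this is the assertion.

Let $h>\frac12$ and $\Delta=[\frac12,h]$. By (6.4), $(h,\dots,\frac32,\frac12;\rho)$ is a word of $H^\bullet A_h$. By Lemma 3.5(1), so is $(h,\dots,\frac32,-\frac12;\rho)$. Its entries do not form a segment, which contradicts (6.4). The other segment is excluded in the same way, using $A_{-h}$. ∎

**6.6. Corollary.** *We have $A_h\simeq\Pi[-k_0]$ for an integer $k_0$ and an irreducible square integrable $\Pi$.*

*Proof.* By (6.4) and Proposition 6.5, a constituent of $A_h$ is either cuspidal or as in Lemma 3.5(3). So all constituents are square integrable. There are no higher extensions between such representations [Mey]. Thus $A_h$ is a sum of shifts of irreducible representations, and Lemma 6.1 shows that there is exactly one summand. ∎

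## 7. The cohomology groups of the towers

For a finite-dimensional continuous representation $M$ of $W$, we have
$$H^0(W,M)=M^W,\qquad H^2(W,M)=M(-1)_W,\qquad\dim H^1=\dim H^0+\dim H^2,$$
and the higher groups vanish. In particular, the terms $H^1$ always survive in the spectral sequence of Proposition 5.4.

**7.1. Proposition.** *If $h>0$, no $A_x$ has a cuspidal constituent.*

*Proof.* Let $\rho$ be a cuspidal constituent of some $A_x$. We show that $h=0$. Since $\rho$ has the same parameter as $\pi$, its reducibility point is $h+1$.

In $H^k(K)$ and $H^k(Q)$, take the multiplicity space of $\sigma\boxtimes\rho$. This is an exact operation, given by restriction to the subgroup generated by the compact subgroups. Then take the $W$-summand whose constituents are of the form $\Lambda(x)$ with $x\in h+\mathbb Z$. Call the results $N^k$ and $Q^k$. We have $[N^k:\Lambda(x)]=[H^kA_x:\rho]$, and an exact sequence
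$$N^{k-3}(-1)\xrightarrow{\ L\ }N^{k-1}\longrightarrow Q^k\longrightarrow N^{k-2}(-1)\xrightarrow{\ L\ }N^k.$$

Grade $N^\bullet$ by the pairs $(x,k)$, using generalized Frobenius eigenspaces. The operator $L$ has bidegree $(-1,2)$, so $N^\bullet$ is a sum of homogeneous Jordan strings for $L$. A string of length $l$ starting at $(x,k)$ contributes exactly two constituents to $Q^\bullet$:
$$\Lambda(x)\ \text{in degree }k+1,\qquad\Lambda(x-l)\ \text{in degree }k+2l.\tag{7.2}$$
Hence $Q^\bullet$ is nonzero in at least two degrees. The total multiplicities of $\Lambda(h)$ and $\Lambda(-h-1)$ in $Q^\bullet$ are those of $\rho$ in $A_h$ and $A_{-h}$. They are equal by Lemma 6.3, and at most one by Corollary 6.6.

Next, decompose the Frobenius semisimplification of each $Q^k$ into monodromy chains. A chain $[u,v]$ has constituents $\Lambda(u),\dots,\Lambda(v)$, with subrepresentation $\Lambda(v)$ and quotient $\Lambda(u)$. It makes $H^1(W,Q^k(1-y))$ nonzero for $y=u$ and for $y=v+1$. For these $y$, the word $(y;\rho)$ occurs in $H^\bullet C_y$.

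By Proposition 5.4, the general linear factor of every constituent of $r_gH^\bullet C_y$ is $\sigma\nu^y$. Lemma 3.5(1) therefore forces $y\in\{0,\pm(h+1)\}$. The possible chains are
$$[-h-1,h],\qquad[0,h],\qquad[-h-1,-1].$$

In view of the multiplicities above, $Q^\bullet$ consists either of the first chain alone, or of the last two, once each. The first case would place $Q^\bullet$ in a single degree. So $h$ is an integer, and the chains $[0,h]$ and $[-h-1,-1]$ lie in distinct degrees $k_+$ and $k_-$.

Now take $y=0$. The spectral sequence has four one-dimensional terms:

- $H^1$ and $H^2$ of $[0,h]$, in total degrees $k_++1$ and $k_++2$;
- $H^0$ and $H^1$ of $[-h-1,-1]$, in total degrees $k_-$ and $k_-+1$.

By Lemma 3.5(1), the word $(0;\rho)$ has even multiplicity in each degree. The first $H^1$ survives, so another term must lie in its degree. This gives $k_-=k_++1$.

The two constituents in (7.2) have different degrees, so they lie in different chains. Thus every string satisfies $x\ge0$, $x-l\le-1$ and $2l-1=k_--k_+=1$. Hence $l=1$ and $x=0$. But $\Lambda(h)$ occurs in $N^\bullet$, so $h=0$. ∎

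**7.3. Proposition.** *For $|x|\le h$, the complex $A_x$ is an irreducible representation $\Pi_x$ placed in degree $h-x$. If $h=0$, it is cuspidal. If $h>0$, there is a cuspidal $\rho$ such that, for all these $x$,*
$$r_{2hg}\Pi_x\simeq(LT_x\Delta^+\oplus LT_x\Delta^-)\boxtimes\rho.$$

*Proof.* Write $A_h=\Pi[-k_0]$ as in Corollary 6.6.

*The case $h=0$.* By Proposition 6.5, $\Pi$ is cuspidal. Lemma 6.3 gives $k_0=-k_0$.

For $h>0$, Proposition 7.1 shows that $\Pi$ is not cuspidal. By Lemma 3.5(3), $r_{2hg}\Pi=\mathrm{St}\,\Delta^+\boxtimes\rho$ for a cuspidal $\rho$. Lemma 6.3 gives
$$A_{-h}\simeq\widehat\Pi[-(2h-k_0)].\tag{7.4}$$

*The case $h\ge1$.* For a cuspidal $\rho'$, let $b^k_\pm(\rho')$ be its multiplicity in $B^k_{\Delta^\pm}$. Formula (6.4) for $x=h$ shows that $b_+^k(\rho')$ is $1$ for $(k,\rho')=(k_0,\rho)$, and $0$ otherwise.

Let $|x|\le h-1$, and let $w$ be a word of $LT_x[1-h,h-1]$. Then $(w,h)$ is a word of $LT_x\Delta^+$, and $(w,-h)$ is a word of $LT_x\Delta^-$. By Proposition 6.5, any $\rho'$ that occurs has reducibility point $h-1$. So $(w,h;\rho')$ and $(w,-h;\rho')$ have equal multiplicities in every admissible representation. Applied to $H^\bullet A_x$, this gives
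$$b_-^{k+1}(\rho')=b_+^k(\rho').$$

There are no cuspidal constituents. Hence, for every $|x|\le h$, formula (6.4) shows that $A_x$ is concentrated in degree $k_0+h-x$, with the stated Jacquet module. The sum is direct because the two terms have different central characters.

Every constituent of $A_x$ accounts for at least one of the two terms. When both terms are nonzero, the words $(w,\pm h)$ show that it accounts for both. So $A_x$ is irreducible. Comparing the case $x=-h$ with (7.4) gives $k_0=0$.

*The case $h=\frac12$.* Here $\Pi$ and $\widehat\Pi$ have the single words $(\frac12;\rho)$ and $(-\frac12;\rho)$. It remains to prove $k_0=0$.

Consider the part of $H^\bullet K$ whose $W$-constituents are half-integral Tate twists. The connecting map of Proposition 5.4 vanishes on it, since $\Pi\not\simeq\widehat\Pi$. Omitting the factor $\sigma$, the corresponding constituents of $H^\bullet Q$ are as follows.

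| constituent | $\Pi(\frac12)$ | $\Pi(-\frac12)$ | $\widehat\Pi(-\frac12)$ | $\widehat\Pi(-\frac32)$ |
|---|---|---|---|---|
| degree | $k_0+1$ | $k_0+2$ | $2-k_0$ | $3-k_0$ |

Take $y=\frac12$. The terms $H^1$ show that the word $(\frac12,\frac12;\rho)$ occurs in $C_y$ in both degrees $k_0+2$ and $k_0+3$. The word $(\frac12,-\frac12;\rho)$ can occur only in degrees $2-k_0$ and $3-k_0$. Lemma 3.5(2) forces $k_0=0$. ∎

*Proof of Theorem 1.2, except (4).* Put $\Pi_{\sigma,i}=\Pi_{h-i}$ and $\pi_\sigma=\rho$. Lemma 6.1 and Proposition 7.3 give the formula in the Grothendieck group, together with (2). For distinct $\sigma$, the real twists of the $\varphi_\sigma$ lie in different blocks of representations of $W$. The formula is therefore a direct sum decomposition.

A tempered parameter is determined by its semisimplification. So (1) follows from Corollary 6.6 and Proposition 7.3.

Let $0\le x<h$. Exactly one word of $\Pi_x$ of maximal length begins with an ordering of $[-h,x]$, namely
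$$(x,x-1,\dots,-h,\ x+1,\dots,h-1;\rho).$$
The corresponding summand of the Jacquet module is $\mathrm{St}[-h,x]\boxtimes\theta_x$, where $\theta_x$ has the single word $(x+1,\dots,h-1;\rho)$. Thus $\theta_x$ is irreducible and square integrable. It embeds in $\sigma\nu^{x+1}\times\dots\times\sigma\nu^{h-1}\rtimes\rho$. The word occurs once there, so $\theta_x$ is the unique irreducible subrepresentation.

By Frobenius reciprocity, $\Pi_x$ embeds in $\mathrm{St}[-h,x]\rtimes\theta_x$. As $x-h<0$, it is the Langlands subrepresentation. The last assertion of (3) is Lemma 6.3. ∎

## 8. The sign characters

Assume that $G$ is unitary or odd orthogonal. Normalize the classification compatibly along Witt towers. The square integrable representations of $G$ and $J$ are written $\pi(\varphi,\varepsilon)$, where $\varepsilon$ attaches a sign to each block $(\sigma,b)$. Let $\chi_{\sigma,b}$ be $-1$ on $(\sigma,b)$ and $1$ on the other blocks. We use the following results.

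**(d)** Call $(\sigma,b)$ *removable* if $\varepsilon(\sigma,b)=\varepsilon(\sigma,b-2)$, with the convention $\varepsilon(\sigma,0)=1$. If $\varphi$ has the form (1.1), then $\pi(\varphi,\varepsilon)$ is cuspidal exactly when no block is removable.

Suppose that $(\sigma,b)$ is removable, and delete the blocks $b$ and $b-2$ to obtain $(\varphi_-,\varepsilon_-)$. The irreducible subrepresentations of $\mathrm{St}[\frac{3-b}2,\frac{b-1}2]\rtimes\pi(\varphi_-,\varepsilon_-)$ are the $\pi(\varphi,\varepsilon')$ such that $\varepsilon'$ extends $\varepsilon_-$ and makes $(\sigma,b)$ removable. See [Mœ], [MR], [MT].

**(e)** For cuspidal $\pi=\pi(\varphi,\varepsilon)$, the following holds modulo properly induced representations [HKW, Theorem 1.0.2]:
$$\sum_k(-1)^k[H^kA]\equiv\sum_{(\sigma,b)}b\,\dim\varphi_\sigma\cdot[\pi(\varphi,\varepsilon\chi_{\sigma,b})].$$
The theorem is stated there for $A(\pi^\vee)^\vee$. By the proof of Lemma 6.3, this has the same alternating sum as $A$.

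*Proof of Theorem 1.2(4).* We use the Euler–Poincaré pairing [SS]. It vanishes on induced representations and between different cuspidal supports. The square integrable representations are orthonormal for it.

*The case $a=a_\sigma\ge2$.* By (e), $\pi(\varphi,\varepsilon\chi_{\sigma,a})$ shares its cuspidal support with a constituent of $A$. By (d), this support is $(\Delta^+,\pi(\varphi_-,\varepsilon_-))$. Hence $\pi_\sigma=\pi(\varphi_-,\varepsilon_-)$.

For $a=2$ we are done. For $a\ge3$, the sign character of $\Pi_{\sigma,0}$ is $\varepsilon\chi_{\sigma,a}$ or $\varepsilon\chi_{\sigma,a-2}$.

If $a\ge4$, the second choice makes $(\sigma,a-2)$ removable. This would give a word beginning with $h-1$, which $\Pi_{\sigma,0}$ does not have.

If $a=3$, let $\Pi'$ be the candidate other than $\Pi_{\sigma,0}$. By (3.4),
$$[\mathrm{St}[0,1]\rtimes\pi_\sigma]=\Pi_{\sigma,0}+\Pi'+\Pi_{\sigma,1}.$$
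Also $\Pi_{\sigma,2}=\widehat\Pi_{\sigma,0}\equiv\Pi_{\sigma,0}$, since $r=2$. Therefore
$$\Pi_{\sigma,0}-\Pi_{\sigma,1}+\Pi_{\sigma,2}\equiv3\,\Pi_{\sigma,0}+\Pi'.$$
Comparison with (e) gives $\Pi_{\sigma,0}=\pi(\varphi,\varepsilon\chi_{\sigma,3})$.

*The case $a_\sigma=1$.* We argue by induction on the number of $\sigma'$ with $a_{\sigma'}=1$, for all dimensions at once. If $\sigma$ is the only one, the cuspidal part of (e) gives the result.

Otherwise choose another such $\sigma'$, on $GL_{g'}$. Add the blocks $(\sigma',3)$ and $(\sigma',5)$ with alternating signs, to obtain a cuspidal $\tilde\pi=\pi(\tilde\varphi,\tilde\varepsilon)$. By induction, $\tilde\pi_1:=\Pi_{\sigma,0}(\tilde\pi)$ has sign character $\tilde\varepsilon\chi_{\sigma,1}$.

Put $\Theta=\Pi_{\sigma',0}(\tilde\pi)$, $\Theta_1=\Pi_{\sigma',0}(\tilde\pi_1)$ and $m=4g'$. Let $S=\mathrm{St}[-1,2]$, formed with $\sigma'$. By the first case,
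$$r_m\Theta=S\boxtimes\pi,\qquad r_m\Theta_1=S\boxtimes\pi(\varphi,\varepsilon\chi_{\sigma,1}).$$
The symmetry of $T\circ T$ exchanges its two actions of $W$ [FS, IX.2]. Applied to $j_!\tilde\pi$, with Corollary 5.3, it gives $A(\Theta)_{\varphi_\sigma}\simeq\Theta_1$.

Apply Proposition 5.2 to $j_!\Theta$. Keep the part with Galois type $\varphi_\sigma$ on which $GL_m$ has the cuspidal support of $S$. The third graded piece vanishes by (5.1).

The first graded piece does not contribute either. Indeed, by Cayley–Hamilton applied to the spectral action for $GL_m$, the $W$-constituents paired with a representation of $GL_m$ occur in its parameter, cf. [Kos]. Here they are real twists of $\varphi_{\sigma'}$.

The second graded piece is $S\boxtimes A(\pi)_{\varphi_\sigma}$. It follows that $\Pi_{\sigma,0}=\pi(\varphi,\varepsilon\chi_{\sigma,1})$. ∎
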